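\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fw}{\mathfrak w}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ran}{\operatorname{Ran}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Steady States of the Interacting Electronic Black Box\\ at Zero Temperature}
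\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\noindent{\bf Abstract.}
We show that a finite sample with an arbitrarily strong interaction, coupled to free electron reservoirs at zero temperature, has steady states, and that their Liouvilleans have no singular continuous spectrum. For a class of point contacts which includes the Anderson impurity model, every non-zero bias makes the steady state unique, and the current obeys a Landauer-B\"uttiker formula with almost everywhere positive transmission.
\end{quote}

\section{Introduction and Main Results}

A finite sample exchanges electrons with several free reservoirs. Its one-particle space $\fh_S\neq\{0\}$ is finite dimensional, as is the space $\fK$ which labels the channels of the reservoirs. The observables form the CAR algebra $\cO$ over
\[
\fh:=\fh_S\oplus L^2(\rr;\fK).
\]
We write $\cO(\fk)$ for the $C^*$-algebra generated by the $a(g)$ with $g$ in a closed subspace $\fk$, and set $\cR_I:=\cO(L^2(I;\fK))$, $\cR:=\cR_\rr$, $\cR_\pm:=\cR_{\rr_\pm}$. The reservoir Hamiltonian is $h_R=i\partial_x$, which the Fourier transform $\hat g(E)=\int e^{iEx}g(x)dx$ turns into multiplication by $E$. Any reservoir with purely absolutely continuous spectrum of finite multiplicity takes this form once uncoupled modes are added. The group $U_t=e^{ith_R}$ acts by $U_tg(x)=g(x-t)$. Electrons at $x>0$ are incoming and those at $x<0$ are outgoing. Let $\tau_0^t$ be the Bogoliubov automorphism induced by $1\oplus U_t$.

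The full dynamics $\tau^t$ is of one of two kinds.
\begin{itemize}
\item[(S)] \emph{Smooth contact.} $\tau$ is obtained by adding $i[V,\,\cdot\,]$ to the generator of $\tau_0$. Here $V$ is an even self-adjoint polynomial in the creation and annihilation operators of $\fh_S$ and of finitely many $\chi_j\in L^2(\rr;\fK)$, and $\hat\chi_j$ lies in the Sobolev space $H^s$ for some $s>1$. Thus $V$ contains the Hamiltonian of the sample, the tunnelling, and any interaction between the sample and the modes $\chi_j$.
\item[(P)] \emph{Point contact} (wide band limit). Given a self-adjoint $h_S$ on $\fh_S$ and a linear map $K:\fh_S\to\fK$, tunnelling at $x=0$ is described by the self-adjoint operator
\begin{equation}\label{h}
h(v\oplus g):=\Big(h_Sv+\tfrac12K^*\big(g(0+)+g(0-)\big)\Big)\oplus ig',
\end{equation}
defined for $g\in H^1(\rr\setminus\{0\};\fK)$ with $g(0+)-g(0-)=iKv$. Then $\tau$ is obtained by adding $i[W,\,\cdot\,]$ to the generator of the Bogoliubov group of $e^{ith}$, where $W\in\cO(\fh_S)$ is even and self-adjoint. We set $H_S:=d\Gamma(h_S)+W$.
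\end{itemize}
None of $V$, $K$, $W$ is assumed to be small.

The reservoirs are described by the gauge invariant quasi-free state $\omega_T$ on $\cR$ with $\omega_T(a^*(g)a(f))=(f,Tg)$, where $T$ is a measurable Fourier multiplier with $0\leq T(E)\leq1$. At zero temperature $T(E)$ is the projection onto the channels whose chemical potential exceeds $E$. We call a state $\eta$ on $\cO$ \emph{admissible} if
\[
\lim_{t\to\infty}\big\|(\eta-\omega_T)|_{\cR_{[t,\infty)}}\big\|=0 .
\]
In particular every extension of $\omega_T$ to $\cO$ is admissible. The \emph{steady state} of $\eta$ is
\[
\eta_+(A):=\lim_{t\to\infty}\frac1t\int_0^t\eta(\tau^s(A))\,ds,\qquad A\in\cO,
\]
if the limit exists. Its \emph{Liouvillean} $L$ is defined in the GNS representation of $\eta_+$ by $e^{itL}\pi(A)\Psi=\pi(\tau^t(A))\Psi$, where $\Psi$ is the cyclic vector. We ask whether $\eta_+$ exists, whether it depends on $\eta$, and whether $\sigma_{\rm sc}(L)$ is empty.

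Without interaction this is the electronic black box model. If its one-particle Hamiltonian has no singular continuous spectrum, steady states exist and their currents are given by the Landauer-B\"uttiker formula \cite{AJPP,N}. Conditions for this were found by Grech, Jak\v si\'c and Westrich \cite{GJW}, whose paper is our starting point. With interaction, steady states in the sense of \cite{R} have been constructed for weak interaction \cite{BM,FMU,JOP,CMP}, and for weak coupling to reservoirs at positive temperature \cite{JP2}. See \cite{BBJPP,DJP} for recent surveys and \cite{M} for results on Bose fields at arbitrary coupling. The regime of the non-equilibrium Kondo effect, where the interaction is strong, the temperature zero and the bias finite, has to our knowledge remained open. In the physics literature the steady state is usually assumed \cite{MW}, or justified order by order at positive temperature \cite{DA}.

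Our first result holds for every $T$.

\begin{theorem}\label{thm1}
For a contact of type {\rm(S)} or {\rm(P)} there is a finite set $\Lambda\subset\rr$, containing $0$, such that the following holds for every admissible state $\eta$.
\begin{enumerate}
\item[(1)] There are bounded functionals $\eta_\theta$, $\theta\in\Lambda$, such that
\[
\lim_{t\to\infty}\Big(\eta(\tau^t(A))-\sum_{\theta\in\Lambda}e^{i\theta t}\eta_\theta(A)\Big)=0,\qquad A\in\cO.
\]
In particular $\eta_+$ exists. The steady states of all admissible states span a finite dimensional space.
\item[(2)] The Liouvillean of $\eta_+$ has no singular continuous spectrum. Its eigenvalues belong to $\Lambda$ and have finite multiplicity.
\end{enumerate}
\end{theorem}

Thus the system retains at most finitely many parameters of its initial state. To exclude these we take a point contact and make two hypotheses.
\begin{itemize}
\item[(H1)] The operators $e^{itH_S}a(K^*e)e^{-itH_S}$, $e\in\fK$, $t\in\rr$, generate the $*$-algebra $\cO(\fh_S)$.
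\item[(H2)] For $E$ in a set of positive Lebesgue measure, the compression of $T(E)$ to $\Ran K$ has all its eigenvalues in the open interval $(0,1)$.
\end{itemize}
Hypothesis (H1) says that no part of the sample is decoupled from the reservoirs. If $K$ is injective it holds for every $W$. Our main result is the following.

\begin{theorem}\label{thm2}
For a contact of type {\rm(P)} satisfying {\rm(H1)} and {\rm(H2)} there is a state $\rho$ such that
\[
\lim_{t\to\infty}\eta(\tau^t(A))=\rho(A)
\]
for all admissible $\eta$ and all $A\in\cO$. The Liouvillean of $\rho$ has a simple eigenvalue at $0$, and the rest of its spectrum is purely absolutely continuous.
\end{theorem}

\noindent{\bf Remark.} At zero temperature and zero bias (H2) fails. The conclusion is then expected to fail for some samples, since an underscreened Kondo impurity keeps a free spin \cite{NB}. Theorem~\ref{thm2} shows that an arbitrarily narrow window of partial occupation erases any such memory, in agreement with the picture of decoherence by the current \cite{RKW}.

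\medskip
Consider now two reservoirs at zero temperature, attached with strengths $\lambda,\nu\in\rr$ to the same orbitals $\delta_1,\dots,\delta_m\in\fh_S$:
\begin{equation}\label{two}
\fK=\cc^m\oplus\cc^m,\quad Kv=\lambda\kappa v\oplus\nu\kappa v,\quad (\kappa v)_j=(\delta_j,v),\quad T=f_\ell\oplus f_r,\quad f_{\ell/r}=1_{(-\infty,\mu_{\ell/r})}.
\end{equation}
The compression in (H2) equals $(\lambda^2f_\ell+\nu^2f_r)/(\lambda^2+\nu^2)$. Hence (H2) holds whenever $\lambda\nu\neq0$ and $\mu_\ell\neq\mu_r$.

The M\o ller morphisms $\gamma_\pm:=\lim_{t\to\pm\infty}\tau^{-t}\circ\tau_0^t$ exist on $\cR$ and describe the incoming ($+$) and outgoing ($-$) electrons. In the state $\rho$ the former have density $T$. The density of the latter is the Fourier multiplier defined by $\rho(\gamma_-(a^*(g)a(f)))=(f,T^{\rm out}g)$. The currents out of the reservoirs are
\[
J_{\ell/r}:=\frac1{2\pi}\int_\rr\tr\big[P_{\ell/r}\big(T(E)-T^{\rm out}(E)\big)\big]dE,
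\]
where $P_{\ell/r}$ project onto the two summands of $\fK$.

\begin{corollary}\label{cor}
In the setting {\rm(\ref{two})} assume {\rm(H1)}, $\lambda\nu\neq0$, $\mu_\ell>\mu_r$, and that $W$ commutes with the number operator $N_S$ of the sample. Then the conclusion of Theorem~\ref{thm2} holds, and:
\begin{enumerate}
\item[(1)] The integrals defining $J_{\ell/r}$ converge absolutely, and
\[
J_\ell=-J_r=\frac1{2\pi}\int_{\mu_r}^{\mu_\ell}\mathcal T(E)\,dE,
\]
where $\mathcal T\in L^1(\rr)$ is determined by
\[
\frac1{2\pi}\int_\rr e^{iEt}\mathcal T(E)\,dE=\frac{\lambda^2\nu^2}{\lambda^2+\nu^2}\sum_{j=1}^m\rho\big(\{a(\delta_j),\tau^t(a^*(\delta_j))\}\big).
\]
\item[(2)] For almost every $E$, $\ 0<\mathcal T(E)\leq 4m\lambda^2\nu^2/(\lambda^2+\nu^2)^2\leq m$.
\end{enumerate}
\end{corollary}

Part (1) is the interacting Landauer-B\"uttiker formula proposed by Meir and Wingreen \cite{MW}. The transmission $\mathcal T$ depends on the bias through $\rho$. By Part (2) no interaction blocks the current completely. The Anderson impurity model is the case $\fh_S=\cc^2$, $\kappa=1$, $W=Un_\uparrow n_\downarrow$, and the corollary applies to it for all $U$ and $h_S$.

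At zero temperature $\omega_T$ is pure and its correlations are not integrable in time. We therefore base the proofs on an operator inequality in which no state appears. It bounds the interacting evolution by the free one, uniformly in time. Let $\Theta$ be the parity automorphism of $\cO$.

\begin{theorem}[Domination]\label{thm3}
For a contact of type {\rm(S)} or {\rm(P)} there is a $\Theta$-invariant unital $C^*$-subalgebra $\cA\subset\cO$ with the following properties.
\begin{enumerate}
\item[(1)] The algebras $\tau^t(\cA)$, $t\in\rr$, decrease with $t$, and their union is dense in $\cO$.
\item[(2)] For every $\varepsilon>0$ there are $r\geq0$ and a map $\Phi:\cA\to\cR_{[-r,\infty)}$ such that
\begin{equation}\label{dom}
\tau^t(X)\leq\tau_0^t(\Phi(X))+\varepsilon\|X\|\qquad\text{for all }t\geq0,\ \ 0\leq X\in\cA.
\end{equation}
The map $\Phi$ is a finite sum of maps $X\mapsto BXB^*$ and $X\mapsto B\Theta(X)B^*$ with $B\in\cO$.
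\end{enumerate}
In case {\rm(P)} one can take $\cA=\cO(\fh_S\oplus L^2(\rr_+;\fK))$ and $r=\varepsilon=0$.
\end{theorem}

\noindent{\bf Remark 1.} Inequality (\ref{dom}) makes the dynamics weakly constrictive. The passage from there to Theorem~\ref{thm1}~(1) is a variant of Komorn\'\i k's theorem on asymptotic periodicity \cite{K,EW}, carried out with the tail algebra of a semigroup of endomorphisms \cite{A}. Incoming and outgoing subspaces \cite{LP} were used at arbitrary coupling for classical open systems in \cite{JP1}, and for quantum Markov chains in \cite{KM}. Conjugating nearby morphisms by an average over a group is a standard device in the perturbation theory of operator algebras \cite{C}.

\noindent{\bf Remark 2.} In Theorem~\ref{thm2} the zero temperature limit commutes with the limit $t\to\infty$. Indeed, let $T_n\to T$ almost everywhere. Any limit point of steady states for the $T_n$ is $\tau$-invariant and equals $\omega_T$ on $\cR_+$. It is therefore admissible, and so equals $\rho$.

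\medskip
Our methods give no rate of convergence. Theorem~\ref{thm2} uses the exact causality of the point contact, and we do not know its analogue for smooth contacts. Hypothesis (S) allows reservoirs of finite band width. It excludes the usual coupling to the last site of a tight binding chain, whose form factor vanishes too slowly at the band edges.

\section{Proofs}

\subsection{Basic formulas}

Set $\phi(g):=a(g)+a^*(g)$. The \emph{graded commutant} of a $*$-algebra generated by odd elements is the set of all $X$ such that $cX=\Theta(X)c$ for every odd $c$ in that algebra.

Let $\fk$ be finite dimensional with orthonormal basis $(e_j)$. The Majorana operators $\phi(e_j),\phi(ie_j)$ generate a finite group $G_\fk$ which spans $\cO(\fk)$. If $c$ is one of them, the automorphism $X\mapsto c\,\Theta(X)c$ changes the sign of $c$ and fixes every field which anticommutes with $c$. These automorphisms generate a group of order $4^{\dim\fk}$. Let $\cE_\fk$ be the \emph{sum} of its elements. Then
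\begin{equation}\label{E}
\cE_\fk\big(\cO(\fk\oplus\fk')\big)\subset\cO(\fk'),\qquad X\leq\cE_\fk(X)\quad\text{for }X\geq0.
\end{equation}
If $\fk$ is any closed subspace and $\fk_n\uparrow\fk$ are finite dimensional, the contractions $4^{-\dim\fk_n}\cE_{\fk_n}$ converge pointwise to a projection onto $\cO(\fk^\perp)$. Hence the graded commutant of $\cO(\fk)$ in $\cO$ is $\cO(\fk^\perp)$.

Let $\alpha_t:=\tau^{-t}\circ\tau_0^t$ and $b_\pm(g):=\gamma_\pm(a^*(g))$. We write $\dot X$ for the derivative of $\tau^t(X)$ at $t=0$. For $g\in C_c^\infty(\rr)$ let $X_g:=\int g(t)\tau^t(X)dt$.

\begin{lemma}\label{basic}
The limits $\gamma_\pm$ exist on $\cR$, and $\tau^t\circ\gamma_\pm=\gamma_\pm\circ\tau_0^t$.
\begin{enumerate}
\item[(1)] In case {\rm(S)}, let $P$ be the projection onto a closed subspace $\fk\subset L^2(\rr;\fK)$. For $B\in\cO(\fk)$ and $\pm t\geq0$,
\[
\|\alpha_t(B)-B\|\leq\varepsilon_\pm(\fk)\|B\|,\qquad
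\varepsilon_\pm(\fk):=C\sum_j\int_0^\infty\|PU_{\mp s}\chi_j\|\,ds,
\]
where $C$ depends only on $V$. If $\fk_n\downarrow\{0\}$ and $\fk_1\subset L^2([-r,\infty);\fK)$, then $\varepsilon_+(\fk_n)\to0$. The same holds for $\varepsilon_-$ if $\fk_1\subset L^2((-\infty,r];\fK)$.
\item[(2)] In case {\rm(P)}, $\tau^t=\tau_0^t$ on $\cR_\pm$ for $\pm t\geq0$, and so $\gamma_\pm$ is the identity on $\cR_\pm$. For $e\in\fK$, $v\in\fh_S$ and $g\in C_c^\infty(\rr)$,
\begin{align}
b_-(ge)&=b_+(ge)+i\,a^*(K^*e)_g,\label{io}\\
\big(a^*(v)_g\big)\dot{\ }&=\big(i[H_S,a^*(v)]\big)_g-\tfrac12a^*(K^*Kv)_g+i\,b_+(gKv).\label{lang}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Replacing each $\chi_j$ in $V$ by its projection onto $(U_t\fk)^\perp$ gives an even element, which commutes with $\tau_0^t(B)$. Hence
\[
\Big\|\frac d{dt}\alpha_t(B)\Big\|=\|[V,\tau_0^t(B)]\|\leq C\|B\|\sum_j\|PU_{-t}\chi_j\|.
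\]
The function $t\mapsto\|1_{\{|x|>t\}}\chi_j\|$ is $O(t^{-s})$ and so integrable on $\rr_+$. This gives the existence of $\gamma_\pm$ and, by dominated convergence, the claims about $\varepsilon_\pm$.

(2) For $f\in C_c^\infty(\rr;\fK)$ we have $h(0\oplus f)=K^*f(0)\oplus h_Rf$ and $[W,a^*(f)]=0$. Therefore
\[
\frac d{dt}\alpha_t(a^*(f))=-i\,\tau^{-t}\big(a^*(K^*f(-t))\big).
\]
Integration gives the existence of $\gamma_\pm$, the first assertion and (\ref{io}). Next let $k(x)=i\varepsilon^{-1}e^{-x/\varepsilon}1_{\{x>0\}}Kv$. The vector $\psi=v\oplus\varepsilon k$ is in the domain of $h$, and $ih\psi=(ih_Sv-\frac12K^*Kv)\oplus k$. Thus
\[
(a^*(\psi))\dot{\ }=i[H_S,a^*(v)]-\tfrac12a^*(K^*Kv)+b_+(k).
\]
Smear this with $g$ and let $\varepsilon\to0$. Since $\psi\to v$ and $g*k\to igKv$ in norm, (\ref{lang}) follows.

In both cases the intertwining relation follows from $\tau^s\alpha_t=\alpha_{t-s}\tau_0^s$.
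\end{proof}

We now fix a representation. In case (S) let $\Omega$ be the inclusion of $L^2(\rr;\fK)$ into $\fh$. In case (P) let $\Omega=\text{s-lim}_{t\to\infty}e^{-ith}U_t$, an isometry which is the identity on $L^2(\rr_+;\fK)$. Let $\omega$ be the quasi-free state on $\cO$ with density $\tilde T:=\Omega T\Omega^*$. It is invariant under the dynamics with $V=0$, respectively $W=0$. It equals $\omega_T$ on $\cR$ in case (S) and on $\cR_+$ in case (P).

We let $\cO$ act in the Araki-Wyss representation \cite{AW}. This is the GNS representation of the pure quasi-free state over $\fh\oplus\fh$ whose density is the projection onto $\{\tilde T^{1/2}f\oplus(1-\tilde T)^{1/2}f\}$. Let $\cM:=\cO''$. Then $\Theta$ extends to $\cM$, and $\tau$ is implemented by a strongly continuous unitary group, its generator being a bounded perturbation of the free one. The word \emph{normal} refers to this representation. We use four standard facts.

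\begin{itemize}
\item[(F1)] The graded commutant of $\cO(\fk)$ in $\cM$ is $\cO(\fk^\perp)''$. This is twisted duality in Fock representations \cite{BJL}, applied to the subspace $\fk\oplus\fh$ of $\fh\oplus\fh$.
\item[(F2)] Let $\omega'$ be a gauge invariant quasi-free state with density $T'$, and let $g$ lie in the spectral subspace where $c\leq T'\leq1-c$. Then $\omega'(\phi(g)B\phi(g))\leq4c^{-1}\|g\|^2\omega'(B)$ for $B\geq0$. Indeed, in the Araki-Wyss representation of $\omega'$ the field $\phi(g)$ acts on the cyclic vector as does an element of the commutant of norm at most $2c^{-1/2}\|g\|$.
\item[(F3)] If von Neumann algebras $\cN_t$ decrease to $\cN_\infty$ and $\zeta$ is a normal functional, then $\|\zeta|_{\cN_t}\|\to\|\zeta|_{\cN_\infty}\|$. This follows from the weak compactness of the unit ball.
\item[(F4)] Let $\mathcal U_t$ be a strongly continuous unitary group and $\mathcal H_0$ a closed subspace. Suppose the spaces $\mathcal U_t\mathcal H_0$ decrease with $t$, have trivial intersection and have dense union. Then $\mathcal U_t$ is unitarily equivalent to translation on a vector valued $L^2(\rr)$, with $\mathcal H_0$ corresponding to $L^2(\rr_+)$ \cite[Ch.~II]{LP}.
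\end{itemize}
By (F1), $\bigcap_t\cR_{[t,\infty)}''=\cc$. Hence by (F3) every normal state on $\cM$ is admissible.

\subsection{Proof of Theorem \ref{thm1}}

Let $\cA$ be the algebra of Theorem~\ref{thm3}, which is proved independently in Section~\ref{last}. Set
\[
\cN:=\cA'',\qquad\cN_t:=\tau^t(\cN),\qquad\cD:=\bigcap_{t\in\rr}\cN_t .
\]
The von Neumann algebra $\cD$ is invariant under $\tau$ and $\Theta$.

The functional $\sigma=\omega\circ\Phi$ is normal and positive, and $\tau_0^t(\Phi(X))\in\cR_{[t-r,\infty)}$. Thus (\ref{dom}) has the following consequence. For every $\varepsilon>0$ there is a normal positive functional $\sigma$ such that, for every admissible $\eta$ and all $t$ larger than some $t_0(\eta,\varepsilon)$,
\begin{equation}\label{con}
\eta(\tau^t(X))\leq\sigma(X)+\varepsilon\|X\|,\qquad0\leq X\in\cA.
\end{equation}
If $\eta$ is normal, Kaplansky's density theorem extends (\ref{con}) to $X\in\cN$.

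\begin{lemma}\label{finite}
$\cD$ is finite dimensional.
\end{lemma}

\begin{proof}
Let $p_1,\dots,p_k\in\cD$ be non-zero orthogonal projections and let $\eta^{(i)}$ be normal states with $\eta^{(i)}(p_i)=1$. Apply (\ref{con}) with $\varepsilon=1/2$ and $X=\tau^{-t}(p_i)\in\cN$. For large $t$ this gives $\sigma(\tau^{-t}(p_i))\geq1/2$ for all $i$, and so $k\leq2\sigma(1)$. A von Neumann algebra with such a bound on its orthogonal families of projections is finite dimensional.
\end{proof}

Hence $\cD$ is spanned by \emph{eigenoperators}, that is, by elements with $\tau^t(x)=e^{i\theta t}x$. Let $\Lambda$ be the finite set of frequencies $\theta$ that occur. Call a normal functional $\zeta$ on $\cN$ an \emph{eigenfunctional} if $\zeta\circ\tau^t=e^{i\theta t}\zeta$ for some $\theta\in\Lambda$ and all $t\geq0$. In that case (F3) gives
\begin{equation}\label{norm}
\|\zeta\|=\|\zeta|_\cD\| .
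\end{equation}
So the eigenfunctionals span a finite dimensional space $\mathcal F$. Each of them extends uniquely, with the same transformation law, to the norm closure $\cB$ of $\bigcup_t\cN_t$. Note that $\cB\supset\cO$.

\medskip\noindent\emph{Part (1).} First let $\eta$ be normal. For $\theta\in\Lambda$ let $\eta_\theta$ be a weak$^*$ limit point in $\cN^*$ of $t^{-1}\int_0^te^{-i\theta s}\eta\circ\tau^s\,ds$ as $t\to\infty$. By (\ref{con}), $|\eta_\theta(p)|\leq\sigma(p)+\varepsilon$ for every projection $p\in\cN$. As $\varepsilon$ is arbitrary, $\eta_\theta(p_\alpha)\to0$ whenever $p_\alpha\downarrow0$. Thus $\eta_\theta$ is completely additive, hence normal, and it is an eigenfunctional. The functional $\eta-\sum_\theta\eta_\theta$ vanishes on $\cD$. By (F3),
\begin{equation}\label{conv}
\lim_{t\to\infty}\Big\|\Big(\eta\circ\tau^t-\sum_{\theta\in\Lambda}e^{i\theta t}\eta_\theta\Big)\Big|_\cA\Big\|=0 .
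\end{equation}

Now let $\eta$ be admissible. Inequality (\ref{con}) extends to the bidual of $\cA$. Evaluating it on the complement of the central support of our representation shows that, for large $s$, the non-normal part of $\eta\circ\tau^s|_\cA$ has norm at most $\varepsilon$. Apply (\ref{conv}) to the normal part. We find that the function $t\mapsto\eta\circ\tau^t|_\cA$ lies within $\varepsilon$ of the orbit of an element of $\mathcal F$, in the seminorm $\limsup_{t\to\infty}\|\cdot\|$. These orbits form a finite dimensional space and $\varepsilon$ is arbitrary. So (\ref{conv}) holds again, with suitable eigenfunctionals $\eta_\theta$. Part (1) follows because $\bigcup_t\tau^t(\cA)$ is dense in $\cO$. The steady state is $\eta_+=\eta_0\in\mathcal F$.

\medskip\noindent\emph{Part (2).} Let $\rho$ be the steady state of an even normal state which is faithful on $\cD$. Then $\rho$ is even, faithful on $\cD$, and normal on every $\cN_t$. Every invariant positive normal functional $\zeta$ on $\cN$ satisfies
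\begin{equation}\label{max}
\zeta\leq C\rho\quad\text{on }\cB
\end{equation}
for some $C$. Indeed, $C\rho-\zeta$ is positive on $\cD$ for large $C$. By (\ref{norm}) its norm equals its value at $1$, so it is positive on $\cN$, and by invariance on $\cB$.

Let $\cK$ be the Hilbert space obtained from $\cB$ with the \emph{symmetrized} inner product
\[
\langle X,Y\rangle:=\rho(X^*Y+YX^*).
\]
We write $[X]$ for the class of $X$, $\|X\|_\rho$ for its norm, and $\cK_t$ for the closure of $[\cN_t]$. By Kaplansky's theorem $[\cO]$ is dense in $\cK$. Hence $\mathcal U_t[X]:=[\tau^t(X)]$ is a strongly continuous unitary group.

\begin{lemma}\label{tail}
$\bigcap_t\cK_t=[\cD]$.
\end{lemma}

\begin{proof}
The map $X\mapsto X^*$ induces a conjugation of $\cK$ which preserves each $\cK_t$. It therefore suffices to consider $\xi\in\bigcap_t\cK_t$ fixed by this conjugation. Choose self-adjoint $X_n\in\cN_n$ with $[X_n]\to\xi$, and $C$ with $\rho(X_n^2)\leq C^2$. For $M>0$ let $q_n$ be the spectral projection of $|X_n|$ for $(M,\infty)$. Along a subnet, $X_n(1-q_n)$ and $q_n$ converge $\sigma$-weakly to elements $x_M$ and $y_M\geq0$ of $\cD$.

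We have $\rho(y_M)\leq C^2/M^2$. Since $\rho$ is faithful on the finite dimensional algebra $\cD$, it follows that $\|y_M\|\to0$ as $M\to\infty$. For $Y\in\bigcup_t\cN_t$ the Cauchy-Schwarz inequality gives
\[
|\langle Y,X_nq_n\rangle|\leq C\rho(Y^*q_nY)^{1/2}+C\rho(Yq_nY^*)^{1/2}.
\]
In the limit, $|\langle[Y],\xi-[x_M]\rangle|\leq2C\|Y\|\,\|y_M\|^{1/2}$. Thus $[x_M]\to\xi$ when tested against a dense subspace. As $[\cD]$ is finite dimensional, $\xi\in[\cD]$.
\end{proof}

By Lemma~\ref{tail} and (F4), $\mathcal U_t$ has purely absolutely continuous spectrum on $\cK\ominus[\cD]$. On $[\cD]$ its generator has eigenvalues in $\Lambda$. By (\ref{max}), the map $[A]\mapsto\pi(A)\Psi$ from $\cK$ to the GNS space of $\eta_+$ is bounded. It has dense range and intertwines $\mathcal U_t$ with $e^{itL}$. Therefore the absolutely continuous subspace of $L$ and the image of $[\cD]$ together span the GNS space. This proves Part (2), with total multiplicity of the eigenvalues at most $\dim\cD$. \qed

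\subsection{Proof of Theorem \ref{thm2}}

We keep the notation of the last section, with $\cA=\cO(\fh_S\oplus L^2(\rr_+;\fK))$. In view of (\ref{norm}) and the last sentence of that section, it suffices to show that $\cD=\cc$. Since $\tau^t=\tau_0^t$ on $\cR_+$ for $t\geq0$, every steady state equals $\omega_T$ on $\cR_+$. By invariance,
\begin{equation}\label{in}
\rho\circ\gamma_+=\omega_T.
\end{equation}

We first remove the channels in $(\Ran K)^\perp$, on which $\tau$ acts by translation. Let $\cR^c$, $\cR^c_+$, $\cA^c$, $\cN^c$, $\cB^c$ be defined like $\cR$, $\cR_+$, $\cA$, $\cN$, $\cB$, with $\Ran K$ in place of $\fK$. The algebra $\cN_t$ lies in the graded commutant of $\cO(L^2((-\infty,t];(\Ran K)^\perp))$. Hence (F1) gives $\cD\subset\cN^c$.

For $g\in L^2(\rr;\Ran K)$ and $Y\in\cB^c$ put
\[
\varphi(g):=\gamma_+(\phi(g))\in\cB^c,\qquad\partial_gY:=\varphi(g)Y-\Theta(Y)\varphi(g).
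\]
These are real-linear in $g$. The anticommutator of two fields is a scalar, and so $\partial_g\partial_{g'}=-\partial_{g'}\partial_g$. If $g$ is supported in $[s,\infty)$, then $\varphi(g)\in\tau^s(\cR_+)\subset\cN_s$.

By (H2) there are $c>0$ and a set $\Delta$ of positive measure on which the compression of $T(E)$ to $\Ran K$ lies between $c$ and $1-c$. Let $\fw$ be the space of $g\in L^2(\rr;\Ran K)$ with $\hat g=0$ outside $\Delta$. For every $s\in\rr$,
\begin{equation}\label{riesz}
\fw+L^2([s,\infty);\Ran K)\quad\text{is dense in }L^2(\rr;\Ran K).
\end{equation}
Indeed, a vector orthogonal to this sum is supported on a half-line and its Fourier transform vanishes on $\Delta$. It is zero by the F.~and M.~Riesz uniqueness theorem.

The plan is to show that $\cD$ does not respond to incoming electrons with energies in $\Delta$. We then use (\ref{riesz}) to remove the restriction on the energies.

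\begin{lemma}\label{window}
There is $C$ such that $\|\partial_gY\|_\rho\leq C\|g\|\,\|Y\|_\rho$ for all $g\in\fw$ and $Y\in\cB^c$.
\end{lemma}

\begin{proof}
Let $\cE=\cE_{\fh_S}$, $\sigma=\omega\circ\cE$ and $0\leq X\in\cA^c$. Then $X\leq\cE(X)=\gamma_+(\cE(X))$. By (\ref{in}) and (F2), applied to the restriction of $\omega_T$ to $\cR^c$,
\[
\rho(\varphi(g)X\varphi(g))\leq\omega_T(\phi(g)\cE(X)\phi(g))\leq4c^{-1}\|g\|^2\sigma(X).
\]
The left side does not change if $g,X$ are replaced by $U_tg,\tau^t(X)$. Averaging over $t\geq0$, we may therefore replace $\sigma$ by its time average. By (\ref{max}),
\[
\rho(\varphi(g)X\varphi(g))\leq C\|g\|^2\rho(X).
\]
Both sides are normal in $X$, since $\varphi(g)$ is a norm limit of elements of $\bigcup_t\cN_t$. So the inequality holds for positive $X\in\cN^c$, and by translation for positive $X\in\cB^c$. Apply it to $Y^*Y$, $YY^*$ and their images under $\Theta$.
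\end{proof}

Let $\cZ:=\{Y\in\cB^c\mid\|Y\|_\rho=0\}$. This space is invariant under $\Theta$ and under taking adjoints. If $Y\in\cZ$, then $\rho(XY)=\rho(YX)=0$ for all $X\in\cB$. Moreover
\begin{equation}\label{module}
\cD\cZ\subset\cZ,\qquad\cZ\cD\subset\cZ,
\end{equation}
because (\ref{max}) applies to the functional $\rho(y^*\cdot y)$ for every eigenoperator $y\in\cD$. We do not know that $\rho$ is faithful, so $\cZ$ may be non-zero.

\begin{lemma}\label{null}
For $x\in\cD$, $n\geq1$ and $g_1,\dots,g_n\in L^2(\rr;\Ran K)$ we have $\partial_{g_1}\cdots\partial_{g_n}x\in\cZ$.
\end{lemma}

\begin{proof}
We may assume that $x$ is an eigenoperator, so that
\begin{equation}\label{const}
\|\partial_{U_tg}x\|_\rho=\|\partial_gx\|_\rho .
\end{equation}
Write $F=\partial_{g_1}\cdots\partial_{g_n}x$ and argue by induction on $n$.

\emph{Step 1. $F\in\cZ$ if some $g_i$ is in $\fw$.} Since the $\partial_g$ anticommute, we may take $i=1$. For $n\geq2$ the claim then follows from the induction hypothesis and Lemma~\ref{window}. For $n=1$ and any $X\in\cA^c$, (\ref{const}) and Lemma~\ref{window} give
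\[
\|\partial_{g_1}x\|_\rho\leq\|\partial_{U_tg_1}X\|_\rho+C\|g_1\|\,\|x-X\|_\rho .
\]
As $t\to\infty$, $\varphi(U_tg_1)-\phi(U_tg_1)\to0$ in norm and $U_tg_1\to0$ weakly. Hence the first term tends to zero. The second can be made arbitrarily small by Kaplansky's theorem.

\emph{Step 2. $[F]\in[\cD]$.} If all $g_i$ are supported in $[s,\infty)$, then $F\in\cN_s$. By Step~1 and multilinearity, $[F]\in\cK_s$ whenever all $g_i$ belong to the space in (\ref{riesz}). By continuity the same is true for arbitrary $g_i$. As $s$ is arbitrary, Lemma~\ref{tail} gives $[F]\in[\cD]$.

\emph{Step 3. $[F]=0$.} Let $n=1$. By Step~2, $g\mapsto[\partial_gx]$ is a bounded real-linear map of finite rank. Hence $[\partial_{U_tg}x]\to0$ as $t\to\infty$, and (\ref{const}) gives the claim.

Let $n\geq2$. Then $F=\varphi Y-\Theta(Y)\varphi$ with $\varphi=\varphi(g_1)$, and $Y\in\cZ$ by the induction hypothesis. For $y\in\cD$,
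\[
\langle y,F\rangle=\rho(y^*\varphi Y)-\rho(y^*\Theta(Y)\varphi)+\rho(\varphi Yy^*)-\rho(\Theta(Y)\varphi y^*).
\]
By (\ref{module}) each of the four products begins or ends with an element of $\cZ$, so each term vanishes. Thus $[F]\perp[\cD]$, and $[F]=0$ by Step~2.
\end{proof}

The next lemma is our substitute for the faithfulness of $\rho$.

\begin{lemma}\label{sep}
If $Y\in\cN^c$ and $\rho\big(\gamma_+(B)^*Y^*Y\gamma_+(B)\big)=0$ for all $B\in\cR^c$, then $Y=0$.
\end{lemma}

\begin{proof}
The set of such $Y$ is a $\sigma$-weakly closed left ideal of $\cN^c$. Hence it equals $\cN^cp$ for a projection $p$. The ideal is invariant under $\Theta$ and under right multiplication by $\cR^c_+$. So $p$ is even and commutes with $\cR_+^c$. By (F1), $p\in\cO(\fh_S)$.

The ideal is also mapped into itself by $\tau^t$ for $t\geq0$, and so $\tau^t(p)\leq p$. The unique tracial state of $\cO$ is faithful and $\tau$-invariant, which forces $\tau^t(p)=p$. Therefore $p\in\cD$. Since $\rho(p)=0$ and $\rho$ is faithful on $\cD$, we get $p=0$.
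\end{proof}

We can now finish the proof. Let $x\in\cD$, $g\in L^2(\rr_+;\Ran K)$ and $Y=\partial_gx\in\cN^c$. In a product $Y\varphi(g_1)\cdots\varphi(g_k)$ move the fields to the left by means of the identity
\[
X\varphi(g')=\varphi(g')\Theta(X)-\partial_{g'}\Theta(X).
\]
Each resulting term ends with an iterated commutator of $x$ or $\Theta(x)$ of order at least one. This factor lies in $\cZ$ by Lemma~\ref{null}. Hence $Y$ satisfies the hypothesis of Lemma~\ref{sep}, and $Y=0$. By (F1) we conclude that
\[
\cD\subset\cO(\fh_S).
\]

Being $\tau$-invariant, $\cD$ then lies in the graded commutant of $\tau^{-t}(\cR)$ for every $t$, and so in those of $\gamma_\pm(\cR)$. Letting $g$ approximate the delta function in (\ref{io}), we see that $\cD$ lies in the graded commutant of $\cO(\Ran K^*)$. Thus $\cD\subset\cO(\ker K)$.

For $v\in\ker K$ we have $h(v\oplus0)=h_Sv\oplus0$. Hence $\dot X=i[H_S,X]$ for all $X\in\cO(\ker K)$. It follows that $\cD$ is invariant under conjugation by $e^{itH_S}$. So $\cD$ lies in the graded commutant of the algebra generated by the operators in (H1). That algebra is $\cO(\fh_S)$, and therefore $\cD=\cc$. \qed

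\subsection{Proof of Corollary \ref{cor}}

Both maps $g\mapsto[b_\pm(g)]$ are isometries into $\cK$ which intertwine $U_t$ and $\mathcal U_t$. Hence
\[
(f,Sg):=\rho\big(\{b_+(f)^*,b_-(g)\}\big)
\]
defines a Fourier multiplier with $\|S(E)\|\leq1$. It is the elastic part of the scattering matrix.

For odd $Y\in\cO$, Wick's theorem gives $\omega(Ya(\psi))=\omega(\{Y,a(\tilde T\psi)\})$. Apply this to $\tau^t(Y)$ and $\psi=\Omega U_tf$, and let $t\to\infty$. Then $\omega\circ\tau^t\to\rho$, and $\tau^t(b_+(f))-a^*(\Omega U_tf)\to0$ in norm for every $f$. We obtain $\rho(Yb_+(f)^*)=\rho(\{Y,b_+(Tf)^*\})$. In particular
\[
\rho(b_-(g)b_+(f)^*)=(f,TSg).
\]
Let $d:=-i(b_--b_+)$. Expanding, we find $\rho(\{d(f)^*,d(g)\})=(f,Ag)$ and $\rho(d(g)d(f)^*)=(f,A^<g)$, where
\[
A=2-S-S^*,\qquad A^<=T^{\rm out}-TS-S^*T+T,\qquad0\leq A^<\leq A\leq4.
\]
By (\ref{io}), $d(ge)=a^*(K^*e)_g$. Hence
\[
\frac1{2\pi}\int_\rr e^{iEt}(e,A(E)e)\,dE=\rho\big(\{a(K^*e),\tau^t(a^*(K^*e))\}\big),
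\]
and $A$ and $A^<$ are integrable. Since $K^*(e\oplus e')=\kappa^*(\lambda e+\nu e')$, there are integrable functions $w,n$ with
\[
\tr P_\ell A=\lambda^2w,\quad\tr P_rA=\nu^2w,\quad\tr P_\ell A^<=\lambda^2n,\quad\tr P_rA^<=\nu^2n,
\]
and $\mathcal T=\lambda^2\nu^2w/(\lambda^2+\nu^2)$. Now $T-T^{\rm out}=T(1-S)+(1-S^*)T-A^<$, and $P_{\ell/r}T=TP_{\ell/r}=f_{\ell/r}P_{\ell/r}$. So the currents are given by the absolutely convergent integrals
\begin{equation}\label{J}
J_\ell=\frac{\lambda^2}{2\pi}\int(f_\ell w-n)\,dE,\qquad J_r=\frac{\nu^2}{2\pi}\int(f_rw-n)\,dE .
\end{equation}

We next prove that $J_\ell+J_r=0$. Let $v$ and $e$ run over orthonormal bases of $\fh_S$ and $\fK$. Put $c_v=a^*(v)_g$ and $r_v=(i[H_S,a^*(v)])_g$. Invariance of $\rho$ gives $\Re\rho(\dot c_vc_v^*)=0$. Inserting (\ref{lang}) and summing over $v$, we get
\[
-2\sum_v\Re\rho(r_vc_v^*)=\sum_e\Big(2\Re\rho\big(ib_+(ge)d(ge)^*\big)-\rho\big(d(ge)d(ge)^*\big)\Big)=\sum_e\big(ge,(T-T^{\rm out})ge\big).
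\]
Let $g\geq0$ be an approximate identity. The right side tends to $J_\ell+J_r$, and the left side tends to $-\rho(i[H_S,N_S])=0$. Eliminating $\int n\,dE$ from (\ref{J}) now proves Part (1).

The matrix $A(E)$ vanishes on $\ker K^*$, so it has rank at most $m$. Hence $(\lambda^2+\nu^2)w=\tr A\leq4m$, which is the upper bound in Part (2). By (H1) some $\delta_j$ is non-zero. Then $[a^*(\delta_j)]$ is a non-zero vector of $\cK_0\ominus[\cD]$. In the representation (F4) it is a function supported on a half-line, whose Fourier transform is therefore non-zero almost everywhere. So its spectral density is positive almost everywhere, and the same is true of $\mathcal T$. \qed

\subsection{Proof of Theorem \ref{thm3}}\label{last}

Write $\cO_s:=\cO(\fh_S\oplus L^2([s,\infty);\fK))$. This is the graded commutant of $\cR_{(-\infty,s]}$ in $\cO$.

\medskip\noindent\emph{Case {\rm(P)}.} Let $\cA=\cO_0$. By Lemma~\ref{basic}, $\tau^{-t}(\cR_-)=\cR_{(-\infty,-t]}$ for $t\geq0$. Hence $\tau^{-t}(\cA)=\cO_{-t}$, which proves (1). Let $\Phi=\cE_{\fh_S}$. By (\ref{E}), $0\leq X\in\cA$ implies $X\leq\Phi(X)\in\cR_+$. Since $\tau^t=\tau_0^t$ on $\cR_+$ for $t\geq0$, (2) follows.

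\medskip\noindent\emph{Case {\rm(S)}.} Here the outgoing and incoming electrons are only approximately free, and the contact region contains infinitely many modes. The following averaging deals with both difficulties. Let $\fk$ be finite dimensional, and let $\beta:\cO(\fk)\to\cO$ be a unital $*$-morphism which commutes with $\Theta$ and satisfies $\|\beta(B)-B\|\leq\varepsilon\|B\|$. Then
\[
y(\beta,\fk):=\frac1{|G_\fk|}\sum_{w\in G_\fk}\beta(w)w^*
\]
is even, and $y=y(\beta,\fk)$ satisfies
\begin{equation}\label{y}
\|y\|\leq1,\qquad\|y-1\|\leq\varepsilon,\qquad\beta(B)y=yB\quad\text{for }B\in\cO(\fk).
\end{equation}

\begin{lemma}\label{inner}
For all large $r$ there is an even unitary $u_r\in\cO$ such that $\gamma_-(B)=u_rBu_r^*$ for $B\in\cR_{(-\infty,-r]}$. Moreover $\|u_r-1\|\to0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
Let $\fk=L^2((-\infty,-r];\fK)$. By Lemma~\ref{basic}, $\varepsilon_-(\fk)\to0$ as $r\to\infty$, and we take $r$ so large that $\varepsilon_-(\fk)<1$. Let $\fk_n$ be spanned by the first $n$ vectors of an orthonormal basis of $\fk$, and put $y_n=y(\gamma_-,\fk_n)$. For $n'>n$,
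\[
y_{n'}=\frac1{|G_{\fk_n}|}\sum_{w\in G_{\fk_n}}\gamma_-(w)\,y(\gamma_-,\fk_{n'}\ominus\fk_n)\,w^* .
\]
Hence $\|y_{n'}-y_n\|\leq\varepsilon_-(\fk\ominus\fk_n)$, which tends to zero by Lemma~\ref{basic}. The limit $y$ of the $y_n$ is even and satisfies $\|y-1\|\leq\varepsilon_-(\fk)$, so it is invertible. It also satisfies $\gamma_-(B)y=yB$ for $B\in\cO(\fk)$. It follows that $y^*y$ commutes with $\cO(\fk)$, and $u_r=y(y^*y)^{-1/2}$ has the required properties.
\end{proof}

Fix one such $r_0$, put $u=u_{r_0}$, and set $\cA:=u\,\cO_{-r_0}u^*$. This is the graded commutant of $\gamma_-(\cR_{(-\infty,-r_0]})$. Hence $\tau^t(\cA)$ is the graded commutant of $\gamma_-(\cR_{(-\infty,t-r_0]})$, and it decreases with $t$. For $t\geq0$ we have $\tau^{-t}(\cA)=u_{r_0+t}\,\cO_{-r_0-t}\,u_{r_0+t}^*$. Since $u_r\to1$, the union of these algebras is dense. This proves (1).

Let $\varepsilon>0$. Choose $r\geq r_0$ and a contraction $u'\in\cO_{-r}$ with $\|u'-u\|\leq\varepsilon$. For $0\leq X\in\cA$, the element $X':=u'u^*Xuu'^*$ is positive, belongs to $\cO_{-r}$, and satisfies $\|X'\|\leq\|X\|$ and $\|X-X'\|\leq2\varepsilon\|X\|$. By Lemma~\ref{basic} there is a decomposition
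\[
\fh_S\oplus L^2([-r,\infty);\fK)=\fk_0\oplus\fk,\qquad\fh_S\subset\fk_0,\quad\dim\fk_0<\infty,\quad\varepsilon_+(\fk)\leq\varepsilon .
\]
We claim that
\begin{equation}\label{key}
Y\leq\alpha_t(\cE_{\fk_0}(Y))+2\varepsilon\|Y\|\qquad\text{for }t\geq0,\ \ 0\leq Y\in\cO_{-r}.
\end{equation}
By continuity we may assume that $Y\in\cO(\fk_0\oplus\fk')$ with $\fk'\subset\fk$ finite dimensional. Let $y=y(\alpha_t,\fk')$ and $B=\cE_{\fk_0}(Y)\in\cO(\fk')$. By (\ref{E}) and (\ref{y}),
\[
Y-2\varepsilon\|Y\|\leq yYy^*\leq yBy^*=\alpha_t(B^{1/2})\,yy^*\,\alpha_t(B^{1/2})\leq\alpha_t(B),
\]
which proves (\ref{key}). Note that the error term does not grow with $\dim\fk_0$.

Finally, set $\Phi(X):=\cE_{\fk_0}(X')$. This map has the required form and takes values in $\cR_{[-r,\infty)}$. Applying $\tau^t$ to (\ref{key}) with $Y=X'$ gives
\[
\tau^t(X)\leq\tau_0^t(\Phi(X))+4\varepsilon\|X\| .
\]
Since $\varepsilon$ was arbitrary, this proves (2). \qed

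\begin{thebibliography}{BBJPP}

\bibitem[A]{A} W. Arveson: Pure $E_0$-semigroups and absorbing states. Commun. Math. Phys. {\bf 187} (1997), 19--43.

\bibitem[AJPP]{AJPP} W. Aschbacher, V. Jak\v si\'c, Y. Pautrat, C.-A. Pillet: Transport properties of quasi-free fermions. J. Math. Phys. {\bf 48} (2007), 032101.

\bibitem[AW]{AW} H. Araki, W. Wyss: Representations of canonical anticommutation relations. Helv. Phys. Acta {\bf 37} (1964), 136--159.

\bibitem[BBJPP]{BBJPP} T. Benoist, L. Bruneau, V. Jak\v si\'c, A. Panati, C.-A. Pillet: Entropic fluctuations in quantum statistical mechanics: a review. arXiv:2610.40463.

\bibitem[BJL]{BJL} H. Baumg\"artel, M. Jurke, F. Lled\'o: Twisted duality of the CAR-algebra. J. Math. Phys. {\bf 43} (2002), 4158--4179.

\bibitem[BM]{BM} D. D. Botvich, V. A. Malyshev: Unitary equivalence of temperature dynamics for ideal and locally perturbed Fermi-gas. Commun. Math. Phys. {\bf 91} (1983), 301--312.

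\bibitem[C]{C} E. Christensen: Near inclusions of $C^*$-algebras. Acta Math. {\bf 144} (1980), 249--265.

\bibitem[CMP]{CMP} H. D. Cornean, V. Moldoveanu, C.-A. Pillet: On the steady state correlation functions of open interacting systems. Commun. Math. Phys. {\bf 331} (2014), 261--295.

\bibitem[DA]{DA} B. Doyon, N. Andrei: Universal aspects of nonequilibrium currents in a quantum dot. Phys. Rev. B {\bf 73} (2006), 245326.

\bibitem[DJP]{DJP} J. Derezi\'nski, V. Jak\v si\'c, C.-A. Pillet: Miniatures on open quantum systems. arXiv:2601.20373.

\bibitem[EW]{EW} E. Yu. Emel'yanov, M. P. H. Wolff: Asymptotic behavior of Markov semigroups on preduals of von Neumann algebras. J. Math. Anal. Appl. {\bf 314} (2006), 749--763.

\bibitem[FMU]{FMU} J. Fr\"ohlich, M. Merkli, D. Ueltschi: Dissipative transport: thermal contacts and tunnelling junctions. Ann. Henri Poincar\'e {\bf 4} (2003), 897--945.

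\bibitem[GJW]{GJW} P. Grech, V. Jak\v si\'c, M. Westrich: The spectral structure of the electronic black box Hamiltonian. arXiv:1208.2420.

\bibitem[JOP]{JOP} V. Jak\v si\'c, Y. Ogata, C.-A. Pillet: The Green-Kubo formula for locally interacting fermionic open systems. Ann. Henri Poincar\'e {\bf 8} (2007), 1013--1036.

\bibitem[JP1]{JP1} V. Jak\v si\'c, C.-A. Pillet: Ergodic properties of classical dissipative systems I. Acta Math. {\bf 181} (1998), 245--282.

\bibitem[JP2]{JP2} V. Jak\v si\'c, C.-A. Pillet: Non-equilibrium steady states of finite quantum systems coupled to thermal reservoirs. Commun. Math. Phys. {\bf 226} (2002), 131--162.

\bibitem[K]{K} J. Komorn\'\i k: Asymptotic periodicity of the iterates of weakly constrictive Markov operators. T\^ohoku Math. J. {\bf 38} (1986), 15--27.

\bibitem[KM]{KM} B. K\"ummerer, H. Maassen: A scattering theory for Markov chains. Infin. Dimens. Anal. Quantum Probab. Relat. Top. {\bf 3} (2000), 161--176.

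\bibitem[LP]{LP} P. D. Lax, R. S. Phillips: \emph{Scattering Theory}. Academic Press, New York, 1967.

\bibitem[M]{M} J. S. M\o ller: Fully coupled Pauli-Fierz systems at zero and positive temperature. arXiv:1210.7500.

\bibitem[MW]{MW} Y. Meir, N. S. Wingreen: Landauer formula for the current through an interacting electron region. Phys. Rev. Lett. {\bf 68} (1992), 2512--2515.

\bibitem[N]{N} G. Nenciu: Independent electron model for open quantum systems: Landauer-B\"uttiker formula and strict positivity of the entropy production. J. Math. Phys. {\bf 48} (2007), 033302.

\bibitem[NB]{NB} P. Nozi\`eres, A. Blandin: Kondo effect in real metals. J. Physique {\bf 41} (1980), 193--211.

\bibitem[R]{R} D. Ruelle: Natural nonequilibrium states in quantum statistical mechanics. J. Stat. Phys. {\bf 98} (2000), 57--75.

\bibitem[RKW]{RKW} A. Rosch, J. Kroha, P. W\"olfle: Kondo effect in quantum dots at high voltage: universality and scaling. Phys. Rev. Lett. {\bf 87} (2001), 156802.

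\end{thebibliography}

\end{document}
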